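\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\new\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
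\newcommand{\cY}{\mathcal{Y}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\myR}{\mathbf{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{The classification of BCM-rational singularities in characteristic zero via surface sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the excellent local rings of equal characteristic zero whose parameter ideals are closed under $I \mapsto IB \cap R$ for every big Cohen-Macaulay algebra $B$. In dimension at least two they are exactly the rings that can be cut down to a rational surface singularity by a regular sequence. The proof builds big Cohen-Macaulay algebras from divisors on a resolution, and over cones these algebras satisfy a Brian\c{c}on-Skoda theorem with exponent two. For Gorenstein rings, we obtain a characterization of compound Du Val singularities by closure operations.
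\end{abstract}
\maketitle

\section{Introduction}

A big Cohen-Macaulay algebra $B$ over a local ring $(R,\fram)$ gives a closure operation $I \mapsto IB \cap R$ on ideals. Following Ma and Schwede \cite{MS21}, an excellent Cohen-Macaulay local ring is called \emph{BCM-rational} if
\[
    JB \cap R = J
\]
for every parameter ideal $J$ and \emph{every} big Cohen-Macaulay algebra $B$. The definition is the same in all characteristics. BCM-rational rings are pseudo-rational, and in characteristic $p>0$ they are exactly the $F$-rational rings \cite[Section 3]{MS21}.

Much is known about these closures when $B$ is chosen well. Rodr\'iguez-Villalobos and Schwede \cite{RS24}, extending work of Hochster and Huneke \cite{HH95}, showed that sufficiently functorial choices satisfy the Brian\c{c}on-Skoda containment
\[
    \overline{J^{n+\lambda-1}} \subseteq J^{\lambda}B
\]
for all $n$-generated ideals $J$ and all $\lambda \geq 1$. For later work that connects such closures with blowups, see \cite{EMRS25,MMRS26,Sch26}. In characteristic zero, particular algebras constructed by ultraproducts have been used to study rational singularities \cite{Sch04}.

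Much less is known about arbitrary $B$. In characteristic $p>0$ they are all controlled by Frobenius \cite{Hoc94,Die07}, but the analogous theory in characteristic zero covers only a restricted class of algebras \cite{DRG19}. Ma and Schwede conjectured that a local ring essentially of finite type over a field of characteristic zero is BCM-rational if and only if it has rational singularities \cite[Section 3]{MS21}. On the other hand, Roberts' example \cite{Rob94} shows that the larger class of solid algebras behaves very differently in characteristic zero and in characteristic $p$.

In this article we find all BCM-rational singularities of equal characteristic zero. Below, $\mJ(\omega_R,\fram^t)$ denotes the multiplier submodule, recalled in Definition~\ref{def.Multiplier}.

\begin{mainthm*}[Theorem~\ref{thm.Main}]
Suppose $(R,\fram)$ is an excellent local ring of dimension $d \geq 2$ that contains $\bQ$ and has a dualizing complex.\footnote{In dimension at most one, BCM-rational means regular.} The following are equivalent.
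\begin{enumerate}[\rm(a)]
    \item $R$ is BCM-rational.
    \item $R$ is normal and Cohen-Macaulay, and $\mJ(\omega_R,\fram^{d-2}) = \omega_R$.
    \item There is a regular sequence $x_3,\dots,x_d \in \fram$ such that $R/(x_3,\dots,x_d)$ is a rational surface singularity (possibly regular).
\end{enumerate}
\end{mainthm*}

Rational singularities are characterized by condition (b) with $0$ in place of $d-2$. So the conjecture of Ma and Schwede must be corrected by exactly this exponent, which changes nothing for surfaces and changes a great deal in higher dimensions. For instance, the cone $x_0^n+\dots+x_d^n=0$ has rational singularities for $n \leq d$, but it is BCM-rational only for $n \leq 2$.

The exponent reflects the existence of big Cohen-Macaulay algebras with very large closures. For reductions of the maximal ideal, we can often replace the number $n$ in the Brian\c{c}on-Skoda containment by $2$.

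\begin{theoremA*}[Theorem~\ref{thm.BS}]
Suppose $(R,\fram)$ is a complete normal local domain of dimension $d \geq 2$ containing $\bQ$. Let $E$ be the scheme-theoretic closed fiber of a log resolution of $\fram$, and assume that $H^0(E,\cO_E)$ is a field. Then there is a big Cohen-Macaulay $R$-algebra $B$ such that
\[
    \overline{J^{\lambda+1}} \subseteq J^{\lambda}B
\]
for every $\lambda \geq 1$ and every parameter ideal $J$ that is a reduction of $\fram$.
\end{theoremA*}

The hypothesis on $E$ holds at the vertex of any normal standard graded domain. The Main Theorem makes no such assumption, and removing it is the most delicate part of the proof.

For Gorenstein rings the classification recovers a class familiar from the minimal model program. We call $R$ \emph{compound Du Val} if its quotient by some regular sequence is a two-dimensional regular ring or a rational double point.

\begin{cor*}[Corollary~\ref{cor.Gorenstein}]
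Suppose $R$ as in the Main Theorem is Gorenstein. Then $IB \cap R = I$ for all ideals $I$ and all big Cohen-Macaulay algebras $B$ if and only if $R$ is compound Du Val. For an isolated Gorenstein singularity of a complex threefold, this holds if and only if the singularity is terminal.
\end{cor*}

We also show that BCM-rational rings containing $\bQ$ have minimal multiplicity, and that the BCM-rational locus of a variety in characteristic zero is open.

\subsection{An outline of the proof}

We start with surfaces. If a class $\eta \in H^2_{\fram}(R)$ dies in a big Cohen-Macaulay algebra, then the formal line bundle $\exp(z\eta)$ on the punctured spectrum has enough sections to extend it to a resolution (Proposition~\ref{prop.Surface}). This gives (c)$\Rightarrow$(a), while (b)$\Rightarrow$(c) is a Bertini argument.

For (a)$\Rightarrow$(b), we attach a big Cohen-Macaulay algebra to any antinef divisor $D$ on a resolution for which $H^0(D,\cO_D)$ is a field (Theorem~\ref{thm.Construction}). We kill cohomology in a differential graded algebra by adjoining variables, as Sullivan does \cite{Sul77}. This takes the place of Hochster's algebra modifications \cite{Hoc94}. It follows that $\mJ(\omega_R,(d-2)D)=\omega_R$ when $R$ is BCM-rational.

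Finally, we produce such a $D$ by shrinking the closed fiber $E$ (Lemma~\ref{lem.Chain}), and we show that the equality $\mJ(\omega_R,(d-2)D)=\omega_R$ forces $D=E$ (Theorem~\ref{thm.Rigidity}). This last step is a higher-dimensional relative of the results of Artin and Lipman on the fundamental cycle of a rational surface singularity \cite{Art66,Lip69}.

\section{Background and preliminaries}

Local rings are Noetherian, although algebras over them need not be.

\begin{definition}[BCM algebras and BCM-rationality]
Suppose $(R,\fram)$ is a local ring of dimension $d$. An $R$-algebra $B$ is \emph{BCM} (balanced big Cohen-Macaulay) if $\fram B \neq B$ and every system of parameters of $R$ is a regular sequence on $B$. An excellent local ring $R$ is \emph{BCM-rational} if it is Cohen-Macaulay and $H^d_{\fram}(R) \to H^d_{\fram}(B)$ is injective for every BCM algebra $B$.
\end{definition}

If $J=(x_1,\dots,x_d)$ is a parameter ideal and $B$ is BCM, then $h \mapsto [h/(x_1\cdots x_d)]$ embeds $B/JB$ into $H^d_{\fram}(B)$. If $R$ is Cohen-Macaulay, the image of $R/J$ contains the socle of $H^d_{\fram}(R)$. So $H^d_{\fram}(R) \to H^d_{\fram}(B)$ is injective if and only if $JB \cap R = J$ for one parameter ideal $J$, or equivalently for all of them. We will use the fact that BCM-rational rings are pseudo-rational, and in particular normal \cite[Section 3]{MS21}.

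\begin{lemma}\label{lem.Completion}
Suppose $B$ is an $R$-algebra with $\fram B \neq B$ and $H^i_{\fram}(B)=0$ for $i<d$. Then the $\fram$-adic completion $\widehat{B}$ is a BCM algebra over $\widehat{R}$, and so over $R$.
\end{lemma}
\begin{proof}
Let $K^{\bullet}$ be the cohomological Koszul complex on a system of parameters $\underline{x}$. The complex $K^{\bullet}\otimes B \simeq K^{\bullet}\otimes \myR\Gamma_{\fram}(B)$ has no cohomology below degree $d$. Hence $H_1(\underline{x};B)=0$, and so $\underline{x}$ is quasi-regular on $B$ \cite[Tag 062I]{Stacks}. Now apply \cite[Theorem 8.5.1 and Corollary 8.5.3]{BH93}.
\end{proof}

In particular, $R$ is BCM-rational if and only if $\widehat{R}$ is. We therefore mostly work in the following setting.

\begin{setting}\label{set.Main}
Let $(R,\fram,k)$ be a complete normal local domain of dimension $d \geq 2$ containing $\bQ$, and let $U = \Spec R \setminus \{\fram\}$. A \emph{model} is a projective birational morphism $Y \to \Spec R$, with $Y$ regular, such that $\fram\cO_Y = \cO_Y(-E)$ for a divisor $E$ whose support $W = E_{\mathrm{red}}$ has simple normal crossings. Models exist, and any nonzero ideal sheaf on a model becomes invertible on a higher model \cite{Hir64}. Since $R$ is normal, $W$ is geometrically connected over $k$, and so $H^0(W,\cO_W)=k$.

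A \emph{cycle} (respectively \emph{$\bQ$-cycle}) is an effective divisor (respectively $\bQ$-divisor) supported on $W$. A $\bQ$-cycle $\Delta$ is \emph{antinef} if $\Delta\cdot\Gamma \leq 0$ for every curve $\Gamma \subseteq W$. We use the same letter for a $\bQ$-cycle and for its pullback to a higher model. The only exception is $W$, which always means the reduced fiber of the model $Y$.
\end{setting}

We need the following form of the relative Kawamata-Viehweg vanishing theorem. For varieties it is \cite[Theorem 1-2-3]{KMM87}, and in the present generality it is due to Murayama.

\begin{theorem}[\cite{Mur25}]\label{thm.KV}
Let $Y$ be a model, and let $f : Y \to X$ be the map to $\Spec R$ or to a model that $Y$ dominates. If $\Delta$ is a $\bQ$-cycle such that $-\Delta$ is $f$-nef, then $R^if_*\,\omega_Y(-\lfloor\Delta\rfloor)=0$ for $i>0$.
\end{theorem}

\begin{definition}[Multiplier submodules]\label{def.Multiplier}
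For a $\bQ$-cycle $\Delta$ on a model $Y$, set
\[
    \mJ(\omega_R,\Delta) = H^0\big(Y,\omega_Y(-\lfloor\Delta\rfloor)\big) \subseteq \omega_R,
\]
and write $\mJ(\omega_R,\fram^t)=\mJ(\omega_R,tE)$. As usual, $\mJ(\omega_R,\Delta)$ is unchanged when $\Delta$ is pulled back to a higher model, and it decreases as $\Delta$ increases. The same definition applies to excellent normal local rings containing $\bQ$ that have a dualizing complex, and it commutes with completion.
\end{definition}

\begin{lemma}\label{lem.Duality}
Let $\Delta$ be an antinef $\bQ$-cycle on a model $Y$.
\begin{enumerate}[\rm(i)]
    \item $H^i_W(Y,\cO_Y(\lfloor\Delta\rfloor))=0$ for $i<d$.
    \item $\mJ(\omega_R,\Delta)=\omega_R$ if and only if $H^d_{\fram}(R) \to H^d_W(Y,\cO_Y(\lfloor\Delta\rfloor))$ is injective.
    \item If $R$ is Cohen-Macaulay and $\mJ(\omega_R,\Delta)=\omega_R$, then $R \to \myR\Gamma(Y,\cO_Y(\lfloor t\Delta\rfloor))$ is a quasi-isomorphism for all rational $t$ with $0 \leq t \leq 1$.
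\end{enumerate}
\end{lemma}
\begin{proof}
By local and Grothendieck duality, $H^i_W(Y,\cO_Y(\lfloor\Delta\rfloor))$ is the Matlis dual of the module $H^{d-i}(Y,\omega_Y(-\lfloor\Delta\rfloor))$. This gives (ii), and together with Theorem~\ref{thm.KV} it gives (i). In the situation of (iii), Theorem~\ref{thm.KV} shows that $\myR\Gamma(Y,\omega_Y(-\lfloor t\Delta\rfloor)) \to \omega_R$ is a quasi-isomorphism. Now apply $\myR\Hom_R(-,\omega_R)$.
\end{proof}

\section{The main result for surfaces}

For two-dimensional standard graded rings, solid closures of homogeneous parameter ideals can be studied with ruled surfaces \cite{Bre03}. We have no grading, so we use deformations of line bundles instead. The passage from $R[[z]]$ to a resolution below is in the spirit of Danilov's work on class groups \cite{Dan70}.

\begin{proposition}\label{prop.Surface}
In Setting~\ref{set.Main}, suppose that $d=2$ and $H^1(Y,\cO_Y)=0$. Then $R$ is BCM-rational.
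\end{proposition}
\begin{proof}
Let $B$ be a BCM algebra and let $x,y$ be a system of parameters. Suppose $u \in R$ satisfies $u=ax+by$ with $a,b \in B$. We must show that $u \in (x,y)R$. Let $K$ be the fraction field of $R$.

We first find enough maps $B \to R$. The module $\Hom_R(B,\omega_R)$ is the Matlis dual of $H^2_{\fram}(B) \neq 0$, and $\omega_R$ embeds in $R$. So the ideal
\[
    \tau = \sum_{\phi \in \Hom_R(B,R)} \phi(B) = \{\phi(1) \mid \phi \in \Hom_R(B,R)\}
\]
is nonzero. Suppose that $\tau$ lies in a height one prime $P$, and pick $f \in (R:_K P)\setminus R$. Then $f\phi$ maps $B$ into $R$ for every $\phi$, so $f\tau \subseteq \tau$. This contradicts normality. Hence there are $\phi_1,\dots,\phi_r$, with $c_i=\phi_i(1) \neq 0$, such that the open sets $U_i = U \setminus V(c_i)$ cover $U$.

Extend each $\phi_i$ to a $K$-linear map $B\otimes_R K \to K$. Set $t=a/y$ and $\theta=u/(xy)$, so that $t-\theta=-b/x$. Consider the power series
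\[
    M_i(z) = \sum_{n \geq 0} \phi_i(t^n)\frac{z^n}{n!} \in K[[z]].
\]
Replacing $t$ by $t-\theta$ multiplies this series by $e^{-\theta z}$. Therefore
\begin{equation}\label{eq.Moments}
    M_i \in R_y[[z]] \qquad\text{and}\qquad e^{-\theta z}M_i \in R_x[[z]].
\end{equation}
The exponentials cancel in the product $G_i = M_i(z)M_1(-z)$. So the coefficients of $G_i$ lie in $R_x \cap R_y = R$, that is, $G_i \in R[[z]]$.

Let $\cY = Y \times_{\Spec R} \Spec R[[z]]$. Every closed point of $\cY$ lies on the regular Cartier divisor $Y=V(z)$, so $\cY$ is regular. Thus the double dual $\cL$ of the ideal sheaf $(G_1,\dots,G_r)\cO_{\cY}$ is invertible. Regard $U$ as an open subset of $Y$, and take $P \in U_i$. The $z$-adic completion of $\cO_{\cY,P}$ is $R_P[[z]]$, and by \eqref{eq.Moments} it contains $G_j/G_i=M_j/M_i$ for all $j$. By faithful flatness, $G_i$ generates $\cL$ at $P$. Consequently, the restriction of $\cL$ to $U[z]/(z^2)$ has transition functions
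\[
    M_j/M_i \equiv (c_j/c_i)\big(1+(g_j-g_i)z\big) \pmod{z^2}, \qquad\text{where } g_i=\phi_i(t)/c_i.
\]
The decomposition $\Pic(Y[z]/(z^2)) = \Pic(Y)\oplus H^1(Y,\cO_Y)$ is compatible with restriction to $U$. So the class of the cocycle $(g_j-g_i)$ in $H^1(U,\cO_U)$ comes from $H^1(Y,\cO_Y)=0$.

Hence there is a $g \in K$ such that $g-g_i$ is regular on $U_i$ for every $i$. Now $g_i$ is regular on $U_i \setminus V(y)$, and $g_i-\theta$ is regular on $U_i \setminus V(x)$. It follows that $g \in R_y$ and $g-\theta \in R_x$. Thus $[u/(xy)]=0$ in $H^2_{\fram}(R)$, which means that $u \in (x,y)R$.
\end{proof}

\subsection{Passing between a ring and its surface sections}

The first statement below is an instance of the deformation property from \cite[Section 3]{MS21}.

\begin{corollary}\label{cor.Deform}
Suppose $R$ is a complete local ring containing $\bQ$, and $x_3,\dots,x_d$ is a regular sequence such that $R'=R/(x_3,\dots,x_d)$ is a rational surface singularity. Then $R$ is BCM-rational.
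\end{corollary}
\begin{proof}
The ring $R$ is Cohen-Macaulay because $R'$ is. Extend the sequence to generators of a parameter ideal $J$. If $B$ is BCM over $R$, then $B'=B\otimes_R R'$ is BCM over $R'$. By Proposition~\ref{prop.Surface}, the map $R/J = R'/JR' \to B'/JB' = B/JB$ is injective.
\end{proof}

\begin{proposition}\label{prop.Bertini}
In Setting~\ref{set.Main}, suppose that $R$ is Cohen-Macaulay and $\mJ(\omega_R,\fram^{d-2})=\omega_R$. Let $x_3,\dots,x_d$ be general $\bQ$-linear combinations of a set of generators of $\fram$. Then they form a regular sequence, and $R/(x_3,\dots,x_d)$ is a rational surface singularity.
\end{proposition}
\begin{proof}
General elements are part of a system of parameters, and so form a regular sequence. View them as sections of the globally generated line bundle $\cO_Y(-E)$, and let $S \subseteq Y$ be their common zero scheme. By Bertini's theorem on the strata of $W$, the scheme $S$ is regular of codimension $d-2$ at each point of $S \cap W$. This set contains all closed points of $S$, so the same holds everywhere on $S$.

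The Koszul complex on these sections resolves $\cO_S$, and its terms are sums of the sheaves $\cO_Y(jE)$ with $0 \leq j \leq d-2$. By Lemma~\ref{lem.Duality}(iii), applying $\myR\Gamma(Y,-)$ to it yields the Koszul complex of $x_3,\dots,x_d$ on $R$. Thus
\[
    R/(x_3,\dots,x_d) \simeq \myR\Gamma(S,\cO_S).
\]
So $S$ is a connected regular surface, and its ring of global functions $R/(x_3,\dots,x_d)$ is a two-dimensional normal domain. Hence $S$ is a resolution of this ring, and $H^1(S,\cO_S)=0$.
\end{proof}

\section{Big Cohen-Macaulay algebras from antinef cycles}

We work in Setting~\ref{set.Main}. By a \emph{filtered DG algebra} we mean a graded-commutative differential graded $R$-algebra $C=\bigoplus_{i \geq 0}C^i$, with differential $\partial$ of degree $+1$, together with a decreasing filtration by $R$-subcomplexes $F^wC$ for $w \in \bZ$. We require that
\[
    1 \in F^0C, \qquad F^wC\cdot F^{w'}C \subseteq F^{w+w'}C, \qquad\text{and}\qquad \textstyle\bigcup_w F^wC=C.
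\]
We call $i$ the \emph{degree} and $w$ the \emph{weight}.

\begin{definition}
A filtered DG algebra $C$ is \emph{admissible} if $H^0(\gr^0C)$ is a field, and
\[
    H^i(\gr^wC)=0 \quad\text{whenever } i \leq d-2,\ \ i+w \leq 0,\ \text{ and } (i,w) \neq (0,0).
\]
\end{definition}

The point of this condition is that it survives when we kill a cocycle whose degree and weight have positive sum.

\begin{lemma}\label{lem.Kill}
Suppose $C$ is admissible, $j \geq 1$, and $a \in F^{1-j}C^j$ is a cocycle. Then there is a map $C \to C'$ of admissible filtered DG algebras that is an isomorphism on $H^0(\gr^0)$ and sends $a$ to a coboundary.
\end{lemma}
\begin{proof}
If the class of $a$ in $H^j(\gr^{1-j}C)$ is nonzero, set $v=1-j$. Otherwise, change $a$ by a coboundary so that $a \in F^{2-j}C$, and set $v=2-j$. Let $C'$ be obtained from $C$ by freely adjoining a variable $\xi$ of degree $j-1$ and weight $v$, with $\partial\xi=a$. Explicitly,
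\[
    F^wC' = \bigoplus_m (F^{w-mv}C)\,\xi^m,
\]
where $m \in \{0,1\}$ if $j-1$ is odd, and $m \geq 0$ if $j-1$ is even. Then $\gr C'$ is obtained from $\gr C$ by adjoining $\xi$, with $\partial\xi$ equal to the image $\bar a \in \gr^vC$ of $a$. Note that the degree and weight of $\xi$ sum to $0$ in the first case and to $1$ in the second.

Fix $(i,w)$ with $i \leq d-2$ and $i+w \leq 0$. We claim that $H^i(\gr^wC) \to H^i(\gr^wC')$ is surjective. This proves the lemma, since the map is injective when $i=0$.

Let $\zeta=\sum_{m=0}^{M}c_m\xi^m$ be a cocycle of $\gr C'$ of degree $i$ and weight $w$, with $M \geq 1$. The leading coefficient $c_M \in \gr C$ is a cocycle of degree at most $d-2$, and its degree and weight have sum at most $0$. If $c_M=\partial b$, we subtract $\partial(b\xi^M)$ from $\zeta$ and conclude by induction on $M$. Suppose instead that $c_M$ is not a coboundary. By admissibility, $c_M$ is then a nonzero element of the field $H^0(\gr^0C)$. So the degree and weight of $\xi^M$ sum to $i+w \leq 0$, which puts us in the first case. But the coefficient of $\xi^{M-1}$ in $\partial\zeta=0$ gives
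\[
    \partial c_{M-1} + Mc_M\bar a = 0.
\]
Since $\bQ \subseteq R$, the cocycle $Mc_M$ is a unit. Hence $\bar a$ is a coboundary, which contradicts the definition of the first case.
\end{proof}

To get an initial admissible algebra we use the relative de Rham complex of a Jouanolou torsor \cite{Jou73}. Models of this kind appear, for instance, in \cite{FHK19}.

\begin{theorem}\label{thm.Construction}
In Setting~\ref{set.Main}, let $D$ be an antinef cycle with support $W$ such that $H^0(D,\cO_D)$ is a field. Then there is a BCM $R$-algebra $B$ such that
\[
    \ker\Big(H^d_{\fram}(R) \to H^d_W\big(Y,\cO_Y((d-2)D)\big)\Big) \subseteq \ker\Big(H^d_{\fram}(R) \to H^d_{\fram}(B)\Big).
\]
In particular, if $R$ is BCM-rational then $\mJ(\omega_R,(d-2)D)=\omega_R$.
\end{theorem}
\begin{proof}
Embed $Y$ in $\bP^n_R$. Let $T \subseteq Y \times_R \check{\bP}^n_R$ consist of the pairs of a point and a hyperplane not containing it. Then $T$ is an affine scheme, and $g : T \to Y$ is a Zariski locally trivial $\bA^n$-bundle. By the algebraic Poincar\'e lemma, $\Gamma(T,\Omega^{\bullet}_{T/Y}\otimes g^*\cF)$ computes $\myR\Gamma(Y,\cF)$ for any quasi-coherent sheaf $\cF$. Set
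\[
    C=\Gamma\big(T \setminus g^{-1}W,\ \Omega^{\bullet}_{T/Y}\big), \qquad F^wC=\Gamma\big(T,\ \Omega^{\bullet}_{T/Y}\otimes g^*\cO_Y(-wD)\big).
\]
This is a filtered DG algebra, and
\[
    H^i(C)=H^i(Y\setminus W,\cO_Y), \qquad H^i(\gr^wC)=H^i(D,\cO_D(-wD)).
\]
For $j \geq 1$, apply Lemma~\ref{lem.Duality}(i) to the first two terms of
\[
    0 \to \cO_Y((j-1)D) \to \cO_Y(jD) \to \cO_D(jD) \to 0.
\]
We find that $H^i(D,\cO_D(jD))=0$ for $i \leq d-2$. So $C$ is admissible. Also $\fram C^0=C^0$, since $T \setminus g^{-1}W$ is affine and lies over $U$.

Apply Lemma~\ref{lem.Kill}, by transfinite induction, to all cocycles in $F^{1-j}C^j$ with $j \geq 1$. Then do the same for the resulting algebra, and repeat countably many times. Since $\gr$ and cohomology commute with direct limits, we obtain a map $C \to C_{\infty}$ to an admissible algebra with the following property.
\begin{equation}\label{eq.Killed}
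    \text{For each } j \geq 1, \text{ every cocycle in } F^{1-j}C_{\infty}^j \text{ is a coboundary in } C_{\infty}.
\end{equation}
Let $1 \leq j \leq d-2$ and $w \leq -j$. By admissibility, a cocycle in $F^wC_{\infty}^j$ is cohomologous to one in $F^{w+1}C_{\infty}^j$. Iterating this and using \eqref{eq.Killed}, we get
\[
    H^j(C_{\infty})=0 \quad\text{for } 1 \leq j \leq d-2.
\]
In the same way, $B_0=H^0(C_{\infty})$ is contained in $F^0C_{\infty}$. So it has an $R$-algebra map to the field $H^0(\gr^0C_{\infty})=H^0(D,\cO_D)$. This field has finite length over $R$, and so $\fram B_0 \neq B_0$.

Each term of $C_{\infty}$ is a $C^0$-module, and therefore $\myR\Gamma_{\fram}(C_{\infty})=0$. The cone of $B_0 \to C_{\infty}$ has no cohomology below degree $d-1$. It follows that $H^i_{\fram}(B_0)=0$ for $i<d$, and that the natural map
\[
    H^d_{\fram}(B_0)=H^{d-1}(U,\widetilde{B_0}) \to \mathbb{H}^{d-1}(U,\widetilde{C_{\infty}})=H^{d-1}(C_{\infty})
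\]
is injective. By Lemma~\ref{lem.Completion}, $B=\widehat{B_0}$ is BCM.

Finally, suppose that $\eta \in H^d_{\fram}(R)=H^{d-1}(U,\cO_U)$ maps to zero in $H^d_W(Y,\cO_Y((d-2)D))$. Then its image in $H^{d-1}(Y\setminus W,\cO_Y)=H^{d-1}(C)$ comes from
\[
    H^{d-1}\big(Y,\cO_Y((d-2)D)\big)=H^{d-1}(F^{2-d}C).
\]
By \eqref{eq.Killed} with $j=d-1$, the class $\eta$ maps to zero in $H^{d-1}(C_{\infty})$. Hence it maps to zero in $H^d_{\fram}(B_0)$, and so in $H^d_{\fram}(B)$. The last assertion follows from Lemma~\ref{lem.Duality}(ii).
\end{proof}

\subsection{A Brian\c{c}on-Skoda theorem with exponent two}

We now combine Theorem~\ref{thm.Construction} with the \v{C}ech argument of Lipman and Teissier \cite{LT81} and a lemma of Hochster, following \cite[Section 3]{RS24}.

\begin{theorem}\label{thm.BS}
In Setting~\ref{set.Main}, suppose that $H^0(E,\cO_E)$ is a field. Then there is a BCM $R$-algebra $B$ such that
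\[
    \overline{J^{\lambda+1}} \subseteq J^{\lambda}B
\]
for every $\lambda \geq 1$ and every reduction $J=(x_1,\dots,x_d)$ of $\fram$.
\end{theorem}
\begin{proof}
The cycle $E$ is antinef, since $\cO_Y(-E)$ is globally generated. Let $B$ be given by Theorem~\ref{thm.Construction} for $D=E$. Take $h \in \overline{J^{\lambda+1}}$ and positive integers $\lambda_1,\dots,\lambda_d$ with sum $\lambda+d-1$. The open sets $Y_i$ on which $x_i$ generates $\cO_Y(-E)$ cover $Y$. On their intersection, $h/(x_1^{\lambda_1}\cdots x_d^{\lambda_d})$ is a section of $\cO_Y((d-2)E)$. It therefore defines a \v{C}ech class in $H^{d-1}(Y,\cO_Y((d-2)E))$, whose restriction to $Y \setminus W$ is the pullback of
\[
    \eta=\big[h/(x_1^{\lambda_1}\cdots x_d^{\lambda_d})\big] \in H^d_{\fram}(R).
\]
So $\eta$ maps to zero in $H^d_W(Y,\cO_Y((d-2)E))$, and hence in $H^d_{\fram}(B)$. This says that $h \in (x_1^{\lambda_1},\dots,x_d^{\lambda_d})B$. The $x_i$ form a permutable regular sequence on $B$, so the intersection of these ideals over all choices of the $\lambda_i$ is $J^{\lambda}B$ by \cite[Lemma 3.5]{RS24}.
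\end{proof}

Suppose $R$ is the completion of a normal standard graded domain $A$ at its vertex. Then $Y$ can be obtained from the total space of $\cO(-1)$ over a resolution of $\Proj A$. In this case $E$ is the zero section, which is integral, and so the theorem applies.

\section{The general case, nilpotents on the closed fiber}

In general $H^0(E,\cO_E)$ may have nilpotent elements, and then Theorem~\ref{thm.Construction} does not apply to $E$. We remove them one at a time.

\begin{definition}
A cycle $D$ is a \emph{shrinking of $E$} if there are antinef cycles
\[
    E=D_0 \geq D_1 \geq \dots \geq D_n=D
\]
on a model $Y$, all with support $W$, such that for $1 \leq i \leq n$ the sheaf $\cO_Y(-D_i)/\cO_Y(-D_{i-1})$ is generated by one global section. This property is preserved by pullback to a higher model.
\end{definition}

\begin{lemma}\label{lem.Chain}
In Setting~\ref{set.Main}, there is a shrinking $D$ of $E$ such that $H^0(D,\cO_D)$ is a field.
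\end{lemma}
\begin{proof}
For a cycle $Z$, let $e(Z)=((-Z)^{d-1}\cdot Z)$, where intersection numbers are taken over $k$. This integer is unchanged by pullback, and it is nonnegative if $Z$ is antinef. Choose a shrinking $D$ of $E$ for which $e(D)$ is minimal.

The ring $H^0(D,\cO_D)$ is Artinian and local. If it is not a field, it contains a nilpotent element $\sigma \neq 0$. Let $\cI \subseteq \cO_Y$ be the preimage of $\sigma\cO_D$. Then $V(\cI)=W$ as sets, and $\cI$ strictly contains $\cO_Y(-D)$. After passing to a higher model, $\cI$ generates an invertible ideal $\cO_Y(-D')$, and $\cO_Y(-D')/\cO_Y(-D)$ is generated by the pullback of $\sigma$. The cycle $Z=D-D'$ is nonzero, because an invertible ideal on a normal scheme is contracted from every higher model. The line bundle $\cO_Z(-D')$ is generated by one section, so
\[
    \cO_Z(-D') \cong \cO_Z.
\]
For a curve $\Gamma \subseteq W$, we thus have $D'\cdot\Gamma=0$ if $\Gamma \subseteq Z$, and $D'\cdot\Gamma=D\cdot\Gamma-Z\cdot\Gamma \leq 0$ otherwise. So $D'$ is antinef, and it is a shrinking of $E$.

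Since $D'$ is trivial on $Z$, the mixed terms in $e(D'+Z)$ vanish, and $e(D)=e(D')+e(Z)$. We get a contradiction by showing that $e(Z)>0$. On each component of $Z$, the divisor $-Z$ agrees numerically with $-D$ and so is nef. It is therefore enough to find a component on which $-Z$ is big.

As $Y$ is projective and birational over $\Spec R$, there is an effective divisor $H$, whose support contains $W$, such that $-H$ is ample. Let $c>0$ be maximal such that $H-cZ$ is effective. Then some component $Z_1$ of $Z$ does not appear in $H-cZ$. The divisor
\[
    -cZ|_{Z_1} = -H|_{Z_1}+(H-cZ)|_{Z_1}
\]
is the sum of an ample and an effective $\bQ$-divisor, and so it is big.
\end{proof}

The sections used to shrink $E$ are defined only on subschemes of $Y$. We will show that a trivial multiplier submodule forces them to lift to $R$, up to terms of higher order. Since $\fram$ generates $\cO_Y(-E)$, this is possible only if nothing was shrunk.

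\begin{theorem}\label{thm.Rigidity}
In Setting~\ref{set.Main}, suppose that $R$ is Cohen-Macaulay and that $D$ is a shrinking of $E$ with $\mJ(\omega_R,(d-2)D)=\omega_R$. Then $D=E$.
\end{theorem}
\begin{proof}
Let $D_0,\dots,D_n$ be as in the definition, and assume $n \geq 1$. Choose a rational number $0<\delta<1$ so small that
\begin{equation}\label{eq.Small}
    \Big\lfloor \frac{(d-1)\delta}{1-\delta}\,D \Big\rfloor = 0 \quad\text{on } Y.
\end{equation}
Set $v_i=1-i\delta/n$, so that $1=v_0>v_1>\dots>v_n=1-\delta$.

\medskip
\noindent\emph{Step 1: a perturbed filtration.}
Choose a positive integer $m$ such that all $m/v_i$ are integers. The ideal sheaf $\sum_i \cO_Y(-(m/v_i)D_i)$ is locally generated by monomials in the equations of $W$. So it becomes invertible after a sequence of blowups of strata $\mu : Y' \to Y$, see \cite{Gow05}. Write the resulting ideal as $\cO_{Y'}(-m\Delta)$. If $W'$ is the reduced fiber of the model $Y'$, then $K_{Y'/Y}=\mu^*W-W'$. By construction, $\Delta \leq D_i/v_i$ for all $i$, and near each point of $Y'$ equality holds for some $i$. In particular,
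\[
    \Delta \leq E \qquad\text{and}\qquad D \leq \Delta \leq D/(1-\delta).
\]
Choose a rational $\epsilon>0$ such that all $v_i$, and the reciprocals of all coefficients of $\Delta$, lie in $\epsilon\bZ$. From now on all weights $w$ are taken in $\epsilon\bZ$. Set
\[
    \cF^w=\cO_{Y'}(-\lceil w\Delta\rceil).
\]
Then $\cF^w\cF^{w'} \subseteq \cF^{w+w'}$, and our choice of $\epsilon$ gives
\begin{equation}\label{eq.Next}
    \cF^{w+\epsilon}=\cO_{Y'}(-\lfloor w\Delta\rfloor-W').
\end{equation}
For positive $a \in \epsilon\bZ$, we have a sheaf of graded rings on $W'$,
\[
    \cA_a=\bigoplus_w \cA_a^w, \qquad\text{where } \cA_a^w=\cF^w/\cF^{w+a}.
\]

For $i \geq 1$ we have $\cO_{Y'}(-D_i) \subseteq \cF^{v_i}$ and $\cO_{Y'}(-D_{i-1}) \subseteq \cF^{v_{i-1}} \subseteq \cF^{v_i+\epsilon}$. So the given generator of $\cO_{Y'}(-D_i)/\cO_{Y'}(-D_{i-1})$ defines a global section of $\cA_{\epsilon}^{v_i}$. Likewise, a finite set of generators of $\fram$ defines global sections of $\cA_{\epsilon}^{1}$. Call all these sections $\sigma_1,\dots,\sigma_r$, and let $w_{\alpha} \in [1-\delta,1]$ be the weight of $\sigma_{\alpha}$.

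Let $y \in W'$, and choose $i$ such that $D_i=v_i\Delta$ near $y$. At $y$ we then have $\cF^{v_i}=\cO_{Y'}(-D_i)$ and $\cF^{v_i+\epsilon}=\cO_{Y'}(-D_i-W')$. By Nakayama's lemma, some $\sigma_{\alpha}$ of weight $v_i$ has the property that each of its lifts $f \in \cF^{v_i}_y$ is a local equation for $v_i\Delta$. Then $f^{-1} \in \cF^{-v_i}_y$. So this $\sigma_{\alpha}$, and any homogeneous lift of it to $\cA_a$, is a unit at $y$.

This has two consequences. First, $\sigma_{\alpha}^{m/v_i}$ is a global section of $\cA_{\epsilon}^m=\cO_{W'}(-m\Delta)$ that does not vanish at $y$. Hence $\Delta$ is antinef. Second, suppose that every $\sigma_{\alpha}$ lifts to a global section of $\cA_a^{w_{\alpha}}$. Then the Koszul complex of $\cA_a$ on these lifts is exact. Writing $w_I=\sum_{\alpha \in I}w_{\alpha}$, its part of weight $w$ is
\[
    \dots \to \bigoplus_{|I|=2}\cA_a^{w-w_I} \to \bigoplus_{|I|=1}\cA_a^{w-w_I} \to \cA_a^w \to 0.
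\]
So for such $a$,
\begin{equation}\label{eq.Koszul}
    H^{i+|I|-1}(\cA_a^{w-w_I})=0 \ \text{ for all } I \neq \emptyset \quad\Longrightarrow\quad H^i(\cA_a^w)=0.
\end{equation}

\medskip
\noindent\emph{Step 2: vanishing in low weights.}
By \eqref{eq.Small}, the round down of $\frac{d-2+\delta}{1-\delta}D$ on $Y$ is $(d-2)D$. Therefore
\[
    \mJ\big(\omega_R,(d-2+\delta)\Delta\big) \supseteq \mJ\Big(\omega_R,\frac{d-2+\delta}{1-\delta}D\Big)=\omega_R.
\]
For $w \leq 0$ we have $\cF^w=\cO_{Y'}(\lfloor -w\Delta\rfloor)$, so Lemma~\ref{lem.Duality}(iii) gives
\begin{equation}\label{eq.Negative}
    H^i(Y',\cF^w)=0 \quad\text{for } i>0 \text{ and } 2-d-\delta \leq w \leq 0.
\end{equation}
We claim also that
\begin{equation}\label{eq.H1}
    H^1(Y',\cF^{w+\epsilon})=0 \quad\text{for } -\delta \leq w \leq \delta.
\end{equation}
For $w<0$ this is part of \eqref{eq.Negative}. For $0 \leq w \leq \delta$, we rewrite \eqref{eq.Next} as
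\[
    \cF^{w+\epsilon}=\cO_{Y'}(K_{Y'/Y}-\lfloor w\Delta\rfloor)\otimes\mu^*\cO_Y(-W).
\]
The first factor has no higher direct images under $\mu$, by Theorem~\ref{thm.KV}. Its direct image is an ideal sheaf that contains the multiplier ideal of the simple normal crossings divisor $\frac{\delta}{1-\delta}D$ on $Y$. That multiplier ideal is $\cO_Y$ by \eqref{eq.Small}. Hence $H^1(Y',\cF^{w+\epsilon})=H^1(Y,\cO_Y(-W))$. This group vanishes, because $R \to H^0(W,\cO_W)=k$ is surjective and $H^1(Y,\cO_Y)=0$ by Lemma~\ref{lem.Duality}(iii).

\medskip
\noindent\emph{Step 3: vanishing in degrees at least two.}
We claim that
\begin{equation}\label{eq.High}
    H^i(\cA_{\epsilon}^w)=0 \quad\text{for } i \geq 2 \text{ and } w \geq 1-i-\delta.
\end{equation}
This is clear for $i \geq d$, since $\dim W'=d-1$. For $i \leq d-1$ and $w<0$, it follows from \eqref{eq.Negative} applied to $\cF^w$ and $\cF^{w+\epsilon}$. For $w \geq 0$ we use induction on $w$, and apply \eqref{eq.Koszul} with $a=\epsilon$. If $|I|=\ell \geq 1$, then
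\[
    w > w-w_I \geq -\ell \geq 1-(i+\ell-1).
\]
So $H^{i+\ell-1}(\cA_{\epsilon}^{w-w_I})=0$ by induction, and the claim follows.

The sheaf $\cA_a^w$ is an iterated extension of sheaves $\cA_{\epsilon}^{w'}$ with $w' \geq w$. So \eqref{eq.High} also holds for $\cA_a^w$, for every $a$. The filtration $\cF^{w+a}$ of $\cF^w$ is cofinal with the $\fram$-adic filtration, so the theorem on formal functions gives
\begin{equation}\label{eq.Formal}
    H^i(Y',\cF^w)=\varprojlim_a H^i(\cA_a^w) \quad\text{for all } i \text{ and } w.
\end{equation}
In particular, $H^2(Y',\cF^w)=0$ for $w \geq -\delta$. Together with \eqref{eq.H1}, this yields
\begin{equation}\label{eq.H1Thick}
    H^1(\cA_a^{w+\epsilon})=0 \quad\text{for all } a \text{ and for } -\delta \leq w \leq \delta.
\end{equation}

\medskip
\noindent\emph{Step 4: lifting the sections.}
We show by induction on $a$ that each $\sigma_{\alpha}$ lifts to a global section of $\cA_a^{w_{\alpha}}$. There is nothing to prove for $a=\epsilon$. Assume the statement for $a$, so that \eqref{eq.Koszul} is available for $\cA_a$. We claim that
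\begin{equation}\label{eq.Obstruction}
    H^1(\cA_a^{w_{\alpha}+\epsilon})=0 \quad\text{for every } \alpha.
\end{equation}
By \eqref{eq.Koszul}, it suffices to check that $H^{\ell}(\cA_a^{w_{\alpha}-w_I+\epsilon})=0$ whenever $|I|=\ell \geq 1$. If $\ell=1$, then $|w_{\alpha}-w_I| \leq \delta$, and we use \eqref{eq.H1Thick}. If $\ell \geq 2$, then $w_{\alpha}-w_I \geq 1-\delta-\ell$, and we use \eqref{eq.High} for $\cA_a$. This proves \eqref{eq.Obstruction}. The exact sequence
\[
    0 \to \cA_a^{w_{\alpha}+\epsilon} \to \cA_{a+\epsilon}^{w_{\alpha}} \to \cA_{\epsilon}^{w_{\alpha}} \to 0
\]
now shows that $\sigma_{\alpha}$ lifts to $\cA_{a+\epsilon}^{w_{\alpha}}$, which completes the induction.

Thus \eqref{eq.Obstruction} holds for all $a$, and $H^1(Y',\cF^{w_{\alpha}+\epsilon})=0$ by \eqref{eq.Formal}. So $\sigma_{\alpha}$ lifts to an element of $H^0(Y',\cF^{w_{\alpha}}) \subseteq \fram$. But $\fram \subseteq H^0(Y',\cF^1)$, since $\Delta \leq E$. Hence $\sigma_{\alpha}=0$ whenever $w_{\alpha}<1$.

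In Step 1 we saw that if $D_i=v_i\Delta$ near a point of $W'$, then some $\sigma_{\alpha}$ of weight $v_i$ is a unit there. So only $i=0$ can occur, and $\Delta=E$. It follows that $E \leq D+\frac{\delta}{1-\delta}D$. Rounding down on $Y$ and using \eqref{eq.Small}, we get $E \leq D$. Hence $D=E$.
\end{proof}

We can now prove the classification.

\begin{theorem}\label{thm.Main}
Suppose $(R,\fram)$ is an excellent local ring of dimension $d \geq 2$ that contains $\bQ$ and has a dualizing complex. The following are equivalent.
\begin{enumerate}[\rm(a)]
    \item $R$ is BCM-rational.
    \item $R$ is normal and Cohen-Macaulay, and $\mJ(\omega_R,\fram^{d-2}) = \omega_R$.
    \item There is a regular sequence $x_3,\dots,x_d \in \fram$ such that $R/(x_3,\dots,x_d)$ is a rational surface singularity.
\end{enumerate}
When these hold, one may take general elements of $\fram$ in {\rm(c)}, and $\widehat{R}$ satisfies the hypothesis of Theorem~\ref{thm.BS}.
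\end{theorem}
\begin{proof}
Conditions (a) and (b) hold for $R$ if and only if they hold for $\widehat{R}$. By excellence, the same is true of (c) for a fixed sequence in $R$. The sequence in Proposition~\ref{prop.Bertini} can be chosen in $R$, so we may assume that $R$ is complete. Then (b)$\Rightarrow$(c) is Proposition~\ref{prop.Bertini}, and (c)$\Rightarrow$(a) is Corollary~\ref{cor.Deform}.

Assume (a), so that $R$ is normal and Cohen-Macaulay. By Lemma~\ref{lem.Chain} there is a shrinking $D$ of $E$ such that $H^0(D,\cO_D)$ is a field. Theorem~\ref{thm.Construction} gives $\mJ(\omega_R,(d-2)D)=\omega_R$, and then Theorem~\ref{thm.Rigidity} gives $D=E$. This proves (b), and shows that $H^0(E,\cO_E)$ is a field.
\end{proof}

\section{Applications and further thoughts}

For Gorenstein rings, parameter ideals control all ideals.

\begin{corollary}\label{cor.Gorenstein}
Suppose $R$ as in Theorem~\ref{thm.Main} is Gorenstein. Then $IB \cap R=I$ for all ideals $I$ and all BCM algebras $B$ if and only if $R$ is compound Du Val. If $R$ is the local ring of an isolated Gorenstein singularity of a complex threefold, this holds if and only if the singularity is terminal.
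\end{corollary}
\begin{proof}
Here $H^d_{\fram}(R)$ is the injective hull of the residue field. So $H^d_{\fram}(R) \to H^d_{\fram}(R)\otimes_R B=H^d_{\fram}(B)$ is injective if and only if $R \to B$ is pure, and then all ideals are contracted from $B$. The condition on ideals is thus equivalent to BCM-rationality. A Gorenstein rational surface singularity is regular or a rational double point \cite{Art66,Lip69}, so the first statement follows from Theorem~\ref{thm.Main}. For the second we use Reid's theorem \cite{Rei83}: the Gorenstein terminal threefold singularities are exactly the isolated compound Du Val points.
\end{proof}

\begin{corollary}\label{cor.Multiplicity}
Suppose $(R,\fram,k)$ as in Theorem~\ref{thm.Main} is BCM-rational. Then $R$ has minimal multiplicity:
\[
    e(R)=\dim_k \fram/\fram^2-d+1.
\]
The cone over a nondegenerate variety $X \subseteq \bP^n_{\bC}$ of positive dimension is BCM-rational at its vertex if and only if $\deg X=\codim X+1$.
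\end{corollary}
\begin{proof}
We may complete $R$. Let $J$ be a minimal reduction of $\fram$. Theorems~\ref{thm.Main} and~\ref{thm.BS} give a BCM algebra $B$ with $\fram^2 \subseteq \overline{J^2} \subseteq JB \cap R=J$. Since $J$ is generated by $d$ elements that are independent in $\fram/\fram^2$, the length $e(R)$ of $R/J$ is as stated. For a cone, this says that $\deg X=\codim X+1$.

Conversely, a variety of minimal degree is arithmetically Cohen-Macaulay, and its general curve section is a rational normal curve \cite{EH87}. So its cone satisfies condition (c).
\end{proof}

It is not apparent from the definition that BCM-rationality passes to nearby points. The classification shows that it does.

\begin{corollary}\label{cor.Open}
Let $X$ be a scheme of finite type over a field of characteristic zero. Then the set of points $x \in X$ for which $\cO_{X,x}$ is BCM-rational is open.
\end{corollary}
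\begin{proof}
Suppose $R=\cO_{X,x}$ is BCM-rational of dimension $d$. If $d \leq 1$, then $X$ is regular near $x$ and we are done. Otherwise take $x_3,\dots,x_d$ as in Theorem~\ref{thm.Main}(c), and take $t_1,\dots,t_r \in R$ lifting a transcendence basis of the residue field. Together these define a map $f$ from a neighborhood of $x$ to $\bA^{r+d-2}$. It is flat of relative dimension two at $x$, and the local ring of its fiber at $x$ is $R/(x_3,\dots,x_d)$.

By \cite[Th\'eor\`eme 4]{Elk78}, after shrinking the neighborhood, $f$ is flat and all its fibers are surfaces with rational singularities. For any point $y$ of this neighborhood, a regular system of parameters at $f(y)$ is then a regular sequence on $\cO_{X,y}$. The quotient is either a rational surface singularity or a regular ring of dimension at most one, and in the latter case $\cO_{X,y}$ is regular. In both cases $\cO_{X,y}$ is BCM-rational.
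\end{proof}

\begin{remark}[Comparison with characteristic $p>0$]
Rational singularities have $F$-rational reductions modulo $p$ for $p \gg 0$, and those reductions are BCM-rational \cite{MS21}. So when $R$ has rational singularities and the first kernel in Theorem~\ref{thm.Construction} is nonzero, the algebra constructed there has no counterpart in large characteristic. The step that fails is Lemma~\ref{lem.Kill}, where we divided by $M$. In characteristic $p$, the $p$-th power of a variable $\xi$ of even degree would be a new cocycle.
\end{remark}

\begin{remark}[Questions left open]
For rings that are not Gorenstein, asking that all ideals be contracted from all BCM algebras is at least as restrictive as BCM-rationality, and we have not classified the rings with this property. We have also not computed the sum of the kernels of the maps $H^d_{\fram}(R) \to H^d_{\fram}(B)$ over all $B$. Theorem~\ref{thm.Construction} bounds it from below, and for Cohen-Macaulay rings Theorem~\ref{thm.Main} says exactly when it is zero. Finally, our classification does not cover mixed characteristic.
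\end{remark}

\begin{thebibliography}{MMRS26}

\bibitem[Art66]{Art66}
{\sc M.~Artin}: \emph{On isolated rational singularities of surfaces}, Amer. J. Math. \textbf{88} (1966), 129--136.

\bibitem[Bre03]{Bre03}
{\sc H.~Brenner}: \emph{Tight closure and projective bundles}, J. Algebra \textbf{265} (2003), 45--78.

\bibitem[BH93]{BH93}
{\sc W.~Bruns and J.~Herzog}: \emph{Cohen-Macaulay rings}, Cambridge Studies in Advanced Mathematics, vol.~39, Cambridge University Press, 1993.

\bibitem[Dan70]{Dan70}
{\sc V.~I. Danilov}: \emph{Rings with a discrete group of divisor classes}, Mat. Sb. \textbf{83} (1970), 372--389.

\bibitem[Die07]{Die07}
{\sc G.~D. Dietz}: \emph{Big Cohen-Macaulay algebras and seeds}, Trans. Amer. Math. Soc. \textbf{359} (2007), 5959--5989.

\bibitem[DRG19]{DRG19}
{\sc G.~D. Dietz and R.~R.G.}: \emph{Big Cohen-Macaulay and seed algebras in equal characteristic zero via ultraproducts}, J. Commut. Algebra \textbf{11} (2019), 511--533.

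\bibitem[EH87]{EH87}
{\sc D.~Eisenbud and J.~Harris}: \emph{On varieties of minimal degree (a centennial account)}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math., vol.~46, Amer. Math. Soc., 1987, pp.~3--13.

\bibitem[Elk78]{Elk78}
{\sc R.~Elkik}: \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978), 139--147.

\bibitem[EMRS25]{EMRS25}
{\sc N.~Epstein, P.~M. McDonald, R.~R.G., and K.~Schwede}: \emph{Closure operations induced via resolutions of singularities in characteristic zero}, arXiv:2504.05554.

\bibitem[FHK19]{FHK19}
{\sc G.~Faonte, B.~Hennion, and M.~Kapranov}: \emph{Higher Kac-Moody algebras and moduli spaces of $G$-bundles}, Adv. Math. \textbf{346} (2019), 389--466.

\bibitem[Gow05]{Gow05}
{\sc R.~A. Goward, Jr.}: \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4805--4812.

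\bibitem[Hir64]{Hir64}
{\sc H.~Hironaka}: \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero. I, II}, Ann. of Math. (2) \textbf{79} (1964), 109--203, 205--326.

\bibitem[Hoc94]{Hoc94}
{\sc M.~Hochster}: \emph{Solid closure}, Contemp. Math., vol.~159, Amer. Math. Soc., 1994, pp.~103--172.

\bibitem[HH95]{HH95}
{\sc M.~Hochster and C.~Huneke}: \emph{Applications of the existence of big Cohen-Macaulay algebras}, Adv. Math. \textbf{113} (1995), 45--117.

\bibitem[Jou73]{Jou73}
{\sc J.-P. Jouanolou}: \emph{Une suite exacte de Mayer-Vietoris en $K$-th\'eorie alg\'ebrique}, Algebraic $K$-theory I, Lecture Notes in Math., vol.~341, Springer, 1973, pp.~293--316.

\bibitem[KMM87]{KMM87}
{\sc Y.~Kawamata, K.~Matsuda, and K.~Matsuki}: \emph{Introduction to the minimal model problem}, Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math., vol.~10, North-Holland, 1987, pp.~283--360.

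\bibitem[Lip69]{Lip69}
{\sc J.~Lipman}: \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{36} (1969), 195--279.

\bibitem[LT81]{LT81}
{\sc J.~Lipman and B.~Teissier}: \emph{Pseudorational local rings and a theorem of Brian\c{c}on-Skoda about integral closures of ideals}, Michigan Math. J. \textbf{28} (1981), 97--116.

\bibitem[MMRS26]{MMRS26}
{\sc L.~Ma, P.~M. McDonald, R.~R.G., and K.~Schwede}: \emph{The Brian\c{c}on-Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings}, Forum Math. Pi \textbf{14} (2026), e19.

\bibitem[MS21]{MS21}
{\sc L.~Ma and K.~Schwede}: \emph{Singularities in mixed characteristic via perfectoid big Cohen-Macaulay algebras}, Duke Math. J. \textbf{170} (2021), 2815--2890.

\bibitem[Mur25]{Mur25}
{\sc T.~Murayama}: \emph{Relative vanishing theorems for $\mathbf{Q}$-schemes}, Algebr. Geom. \textbf{12} (2025), arXiv:2101.10397.

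\bibitem[Rei83]{Rei83}
{\sc M.~Reid}: \emph{Minimal models of canonical $3$-folds}, Algebraic varieties and analytic varieties (Tokyo, 1981), Adv. Stud. Pure Math., vol.~1, North-Holland, 1983, pp.~131--180.

\bibitem[Rob94]{Rob94}
{\sc P.~Roberts}: \emph{A computation of local cohomology}, Contemp. Math., vol.~159, Amer. Math. Soc., 1994, pp.~351--356.

\bibitem[RS24]{RS24}
{\sc S.~Rodr\'iguez-Villalobos and K.~Schwede}: \emph{The Brian\c{c}on-Skoda theorem via weak functoriality of big Cohen-Macaulay algebras}, arXiv preprint, June 2024.

\bibitem[Sch04]{Sch04}
{\sc H.~Schoutens}: \emph{Canonical big Cohen-Macaulay algebras and rational singularities}, Illinois J. Math. \textbf{48} (2004), 131--150.

\bibitem[Sch26]{Sch26}
{\sc K.~Schwede}: \emph{Factoring maps to big Cohen-Macaulay algebras through blowups}, arXiv:2607.08965.

\bibitem[Sta]{Stacks}
{\sc The Stacks Project Authors}: \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

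\bibitem[Sul77]{Sul77}
{\sc D.~Sullivan}: \emph{Infinitesimal computations in topology}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{47} (1977), 269--331.

\end{thebibliography}

\end{document}
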